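\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Ztr}{\mathbb{Z}_{\mathrm{tr}}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Cor}{\mathbf{Cor}}
\newcommand{\PST}{\mathbf{PST}}
\newcommand{\NST}{\mathbf{NST}}
\newcommand{\RSC}{\mathbf{RSC}}
\newcommand{\MCor}{\mathbf{\underline{M}Cor}}
\newcommand{\MNST}{\mathbf{\underline{M}NST}}
\newcommand{\DM}{\mathbf{DM}^{\mathrm{eff}}}
\newcommand{\DR}{\mathbf{DR}^{\mathrm{eff}}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\uHom}{\operatorname{\underline{Hom}}}
\newcommand{\Tr}{\operatorname{Tr}}
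\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\ol}{\overline}
\newcommand{\bcube}{\ol{\square}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{nota}[lemma]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Cohomology and extensions of reciprocity sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any perfect field, the cohomology presheaves of a reciprocity sheaf have reciprocity. This was conjectured by Kahn--Saito--Yamazaki and proved by Saito assuming resolution of singularities. We also prove that reciprocity sheaves are closed under extensions of Nisnevich sheaves with transfers. It follows that the complexes whose cohomology sheaves have reciprocity form a triangulated category, which contains Voevodsky's effective motives.
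\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field, and let $\PST$ and $\NST$ be the categories of presheaves and of Nisnevich sheaves with transfers on smooth $k$-schemes. Voevodsky's category $\DM(k)$ sits inside $D(\NST)$ as the category of complexes with homotopy invariant cohomology sheaves. Three properties of homotopy invariance lie behind this description (see \cite{Voe}):
\begin{enumerate}[label=(\roman*)]
\item\label{it:i} It passes from $F\in\PST$ to the sheaf $F_{\Nis}$.
\item\label{it:ii} It passes from $F\in\NST$ to the presheaves $H^i_{\Nis}(-,F)$.
\item\label{it:iii} It is stable under extensions in $\NST$.
\end{enumerate}

With a larger category of motives in view, Kahn, Saito and Yamazaki introduced in \cite{KSY1} and \cite{KSY2} a weaker condition, called \emph{reciprocity}. It is satisfied for example by smooth commutative algebraic groups, by $\Omega^j$ and by $W_m\Omega^j$. The analogues of \ref{it:i} and \ref{it:ii} for reciprocity are part of \cite[Conjecture 1]{KSY1}. In \cite{Sai20}, Saito proved \ref{it:i} in general, and \ref{it:ii} in characteristic zero or assuming resolution of singularities.

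Our first result removes this assumption.

\begin{thm}\label{thm:cohomology}
Let $F$ be a reciprocity sheaf over a perfect field. Then the presheaf with transfers $H^i_{\Nis}(-,F)$ has reciprocity for all $i\geq 0$.
\end{thm}

Property \ref{it:iii} is immediate for homotopy invariance. For reciprocity it is not, because each section is only invariant under its own class of homotopies. The question of stability under extensions also goes back to \cite{KSY1}, and to our knowledge it was open even in characteristic zero. We settle it for sheaves.\footnote{We do not know whether the same holds for arbitrary presheaves with transfers.}

\begin{thm}\label{thm:extension}
Let $0\to F'\to F\to F''\to 0$ be an exact sequence in $\NST$. If $F'$ and $F''$ are reciprocity sheaves, then so is $F$.
\end{thm}

The two theorems have the following consequences:
\begin{enumerate}
\item (Corollary \ref{cor:zariski}) If $F\in\PST$ has reciprocity, then the presheaves $H^i_{\Zar}(-,F_{\Zar})$ and $H^i_{\Nis}(-,F_{\Nis})$ agree and have reciprocity.
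\item (Corollary \ref{cor:DR}) The complexes whose cohomology sheaves have reciprocity form a triangulated category $\DR(k)$, with
\[
\DM(k)\subseteq \DR(k)\subseteq D(\NST).
\]
It has a $t$-structure whose heart is the category of reciprocity sheaves, and it is stable under $R\uHom(\Ztr(X),-)$ for every smooth $X$.
\end{enumerate}

Let us sketch the proof of Theorem \ref{thm:cohomology}. A class in $H^i_{\Nis}(X,F)$ extends, with poles, to some compactification of $X$, which may be singular. Its pullback along a homotopy with modulus then lives on a modification $V$ of $Y\times\P^1$ at infinity, whereas the cube invariance theorem of \cite{Sai20} concerns smooth models. We embed $V$ in a projective bundle over $Y\times\P^1$ and push the class to this smooth scheme. By purity, the pushforward only has to be constructed at the points of codimension one of $V$. There $V$ is smooth, but it can be tangent to the divisor at infinity, so the Gysin map of Binda--R\"ulling--Saito \cite{BRS} does not apply directly. We restore transversality on a finite cover (Lemma \ref{lem:gysin}). The use of cohomology with supports as a substitute for resolution is due to Chatzistamatiou--R\"ulling \cite{CR}, and was developed for reciprocity sheaves in \cite{BRS}.

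For Theorem \ref{thm:extension}, we measure the pole of a section along a divisor by comparing its values at two nearby points. This defines the \emph{level} of the section (Definition \ref{def:level}). It is a variant of the Abbes--Saito filtration \cite{AS}, \cite{TSai}, which R\"ulling--Saito \cite{RS} compared with the modulus for sheaves already known to have reciprocity. Finiteness of the level is stable under extensions. The main point is to recover a modulus from it without knowing reciprocity in advance (Theorem \ref{thm:generic}). For this we estimate the level of a transfer, and we descend a modulus along a finite \'etale cover. The degree of this cover is arbitrary, so de Jong's alterations can be used with integral coefficients.

\begin{nota}
We write $\Sm$ for the category of smooth separated $k$-schemes of finite type. Cohomology is Nisnevich cohomology unless stated otherwise. We extend presheaves on $\Sm$ by colimits to essentially smooth schemes, i.e.\ to cofiltered limits of smooth schemes along affine \'etale maps. A \emph{function field} is a finitely generated extension of $k$. Since $k$ is perfect, a regular curve over a function field is essentially smooth over $k$.
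\end{nota}

\begin{nota}
A \emph{geometric DVR} is the henselization of the local ring of a smooth scheme at a point of codimension one. For such a ring $R$, with maximal ideal $\fm_R$, and for $F\in\PST$, we put
\[
F^+(R):=\ker\bigl(F(R)\to F(R/\fm_R)\bigr).
\]
\end{nota}

\section{Recollections}

We collect here the definitions and the results from the literature that the proofs rely on.

\subsection{Recollections on modulus pairs}
A \emph{modulus pair} $\cX=(\ol X,D)$ consists of a separated $k$-scheme of finite type and an effective Cartier divisor on it, such that the \emph{interior} $X=\ol X-|D|$ is smooth. It is \emph{proper} if $\ol X$ is. The group $\MCor((\ol Y,E),(\ol X,D))\subseteq\Cor(Y,X)$ is generated by the prime correspondences whose closure in $\ol Y\times\ol X$ is proper over $\ol Y$ and satisfies $E\geq D$ after pullback to its normalization. For $Y\in\Sm$ we put $\bcube_Y:=(Y\times\P^1,Y\times\infty)$.

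\begin{remark}\label{rmk:compare}
Let $(\ol X,D)$ and $(\ol X',D')$ have the same interior, and let $\ol X'$ be proper. On the closure of the diagonal, the pullbacks of $D$ and $D'$ have the same support. Hence the identity of the interior is a morphism $(\ol X,nD)\to(\ol X',D')$ for $n\gg0$.
\end{remark}

An additive presheaf $M$ on $\MCor$ induces a presheaf $M_{\cX}\colon U\mapsto M(U,D_{|U})$ on the small Nisnevich site of $\ol X$. The presheaves for which every $M_{\cX}$ is a sheaf form a Grothendieck abelian category $\MNST$. By \cite[Theorem 2]{KMSY1}, for $M\in\MNST$ we have
\begin{equation}\label{eq:ext}
\Ext^i_{\MNST}(\Ztr(\cX),M)\cong\varinjlim_{\pi\colon V\to\ol X}H^i(V,M_{(V,\pi^*D)}),
\end{equation}
where $\pi$ runs over the proper morphisms that are isomorphisms over $X$ and for which $\pi^*D$ is a Cartier divisor. The functor $\underline{\omega}_!\colon\MNST\to\NST$ given by $\underline{\omega}_!M(X)=M(X,\emptyset)$ is exact and sends $\Ztr(\cX)$ to $\Ztr(X)$ (see \cite{KMSY2}). It therefore induces a map
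\begin{equation}\label{eq:restriction}
\Ext^i_{\MNST}(\Ztr(\cX),M)\to\Ext^i_{\NST}(\Ztr(X),\underline{\omega}_!M)=H^i(X,\underline{\omega}_!M),
\end{equation}
natural in $\cX\in\MCor$. Under \eqref{eq:ext} this is the restriction to the interior, since both are morphisms of $\delta$-functors and they agree for $i=0$.

\subsection{Recollections on reciprocity}
Let $F\in\PST$, let $a\in F(X)$, and let $\cX$ be a proper modulus pair with interior $X$. One says that $a$ \emph{has modulus} $\cX$ if, for all $Y\in\Sm$ and all $H\in\MCor(\bcube_Y,\cX)$, the section $H^*a\in F(Y\times\A^1)$ has the same restrictions to $Y\times0$ and $Y\times1$. One says that $F$ \emph{has reciprocity} if each of its sections has a modulus.

These presheaves form a full subcategory $\RSC\subseteq\PST$, closed under subobjects, quotients and direct sums. It contains the homotopy invariant presheaves, and it contains the image of $a\colon\Ztr(X)\to F$ whenever $a$ has a modulus (see \cite[\S2]{KSY2}). The category of \emph{reciprocity sheaves} is $\RSC_{\Nis}:=\RSC\cap\NST$.\footnote{The original definition in \cite{KSY1} asks for a modulus only when $X$ is quasi-affine. By \cite[\S3]{KSY2} it gives the same sheaves, and it is implied by the definition used here.}

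A modulus can be tested on curves. By a \emph{curve} over a function field $K$ we mean a connected regular projective curve $C$. If $a\in F(C^\circ)$ for a dense open $C^\circ\subseteq C$, and $f\in K(C)^\times$ has its divisor in $C^\circ$, we put
\[
\langle a,f\rangle:=\sum_{x\in C^\circ}v_x(f)\Tr_{k(x)/K}(a_{|x})\in F(K).
\]

\begin{lemma}\label{lem:curve-test}
Assume that $F(Y)\to F(k(Y))$ is injective for all connected $Y\in\Sm$. Then $a\in F(X)$ has modulus $(\ol X,D)$ if and only if $\langle\gamma^*a,f\rangle=0$ for every curve $C$ over a function field, every $k$-morphism $\gamma\colon C\to\ol X$ whose image meets $X$, and every $f\equiv1\bmod\gamma^*D$.
\begin{proof}
This is standard (compare \cite{KSY1}). By injectivity, it is enough to test the definition on $Y=\Spec K$. The normalized closure of a prime correspondence $H$ is then a curve $C$, with a map $\gamma\colon C\to\ol X$ and a finite map $t\colon C\to\P^1_K$ such that $t^*\infty\geq\gamma^*D$. Conversely, every such $(C,\gamma,t)$ gives an admissible correspondence by pushforward. Put $f=t/(t-1)$. The inequality says that $f\equiv1\bmod\gamma^*D$, and the difference of the two restrictions of $H^*a$ is $\langle\gamma^*a,f\rangle$.
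\end{proof}
\end{lemma}

Every $F\in\RSC_{\Nis}$ has a canonical extension $\tF\in\MNST$ with $\underline{\omega}_!\tF=F$ (see \cite{KSY2} and \cite[\S1]{BRS}). We have $\tF(\cX)\subseteq F(X)$, and for $\cX$ proper this is the group of sections with modulus $\cX$. By Remark \ref{rmk:compare}, if $j\colon X\to\ol X$ is the inclusion, then
\begin{equation}\label{eq:union}
j_*F_X=\bigcup_{n\geq1}\tF_{(\ol X,nD)}.
\end{equation}

\begin{thm}[Saito]\label{thm:saito}
The following statements hold.
\begin{enumerate}
\item If $F\in\RSC$, then $F_{\Nis}\in\RSC_{\Nis}$. In particular, $\RSC_{\Nis}$ is closed under subobjects, quotients and direct sums in $\NST$.
\item Let $F\in\RSC_{\Nis}$, let $P\in\Sm$, and let $B\subseteq P$ be a smooth divisor, possibly empty. If $x\in P$ has codimension $c$, then $H^i_x(P,\tF_{(P,B)})=0$ for $i\neq c$.
\item For $F\in\RSC_{\Nis}$ and $Y\in\Sm$, the pullback $H^i(Y,F)\to H^i(Y\times\P^1,\tF_{\bcube_Y})$ is an isomorphism.
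\end{enumerate}
\end{thm}

These are \cite[Theorems 0.1, 0.2 and 9.3]{Sai20}, together with \cite[Corollary 2.4]{Sai23} for the case $B\neq\emptyset$ of (2). None of them assumes resolution of singularities. Neither does the next result, which combines \cite[\S\S6--8]{BRS} with the cancellation theorem of \cite{MS}.

\begin{thm}[Binda--R\"ulling--Saito, Merici--Saito]\label{thm:BRS}
Let $F\in\RSC_{\Nis}$ and $m\geq0$. The twist $G:=F\langle m\rangle$ is a reciprocity sheaf, equipped with the following maps.
\begin{enumerate}
\item Let $P\in\Sm$, let $D$ be an effective divisor with smooth (possibly empty) support, and let $\iota\colon W\to P$ be a smooth closed subscheme of codimension $m$ transversal to $|D|$. There is a Gysin map
\[
g_\iota\colon\iota_*\tF_{(W,\iota^*D)}[-m]\to\tG_{(P,D)}\quad\text{in }D(P_{\Nis}),
\]
compatible with \'etale base change.
\item Let $\Pi\to Y$ be a projective bundle of relative dimension $m$ in $\Sm$. There is a trace $\tr\colon H^{i+m}(\Pi,G)\to H^i(Y,F)$, compatible with smooth base change, such that $\tr\circ g_\iota=\mathrm{id}$ for every section $\iota\colon Y\to\Pi$.
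\end{enumerate}
\end{thm}

\subsection{Recollections on dilatations}\label{ssec:dilatation}
Let $P\in\Sm$, let $D=\sum n_iD_i$ be a divisor with all $n_i\geq2$, and put $U=P-|D|$. The support of $D$ may be singular. Blow up $P\times P$ along the diagonally embedded subscheme $D$. The \emph{dilatation} $P^{(D)}$ is the open subscheme of the blow-up on which $p_1^*D$ and $p_2^*D$ both equal the exceptional divisor (see \cite{TSai}, \cite{RS}).

If $x_1,\ldots,x_d$ are local \'etale coordinates on $P$ and $f$ is a local equation of $D$, put
\[
h_j:=(p_2^*x_j-p_1^*x_j)/p_1^*f.
\]
Along $p_1^{-1}(D)$, these functions are \'etale coordinates relative to $p_1$. Since all $n_i\geq2$, the function $p_2^*f/p_1^*f$ equals $1$ on $p_1^{-1}(|D|)$. This gives the following properties:
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The map $p_1\colon P^{(D)}\to P$ is smooth. The inverse image of $U$ is $U\times U$, and the inverse image of $D$ is a vector bundle over $D$.
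\item\label{D2} The diagonal lifts to a section $\Delta\colon P\to P^{(D)}$, defined near $p_1^{-1}(D)$ by $h_1=\dots=h_d=0$.
\item\label{D3} Let $R$ be a DVR, and let $\beta_1,\beta_2\colon\Spec R\to P$ send the generic point to $U$ and the closed point to $D$. If they agree on $\beta_1^*D$, then $(\beta_1,\beta_2)$ lifts uniquely to $P^{(D)}$.
\end{enumerate}

\section{Complements on unramified sheaves}\label{sec:level}

We call $F\in\NST$ \emph{unramified} if, for $X\in\Sm$ and $Z\subseteq X$ closed, the map $F(X)\to F(X-Z)$ is injective when $Z$ has codimension $\geq1$ and bijective when $Z$ has codimension $\geq2$. By the sheaf property, a section on a dense open subset then extends to $X$ if and only if it lies in $F(\cO^h_{X,x})$ for each point $x$ of codimension one. Throughout this section, $F$ is an unramified sheaf with transfers.

\begin{defn}\label{def:level}
Let $\cO_L$ be a geometric DVR with fraction field $L$ and uniformizer $s$, and let $n\geq2$. An \emph{$n$-close pair} is a pair of injective local $k$-homomorphisms $\gamma_1,\gamma_2\colon\cO_L\to R$ to a geometric DVR which are congruent modulo $\gamma_1(s)^n$. It is \emph{generic} if $\gamma_1(s)$ is a uniformizer and the residue field extension is purely transcendental.

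We say that $a\in F(L)$ has \emph{level} $\leq n$ if
\begin{equation}\label{eq:level}
\gamma_1(a)-\gamma_2(a)\in F^+(R)
\end{equation}
for all $n$-close pairs. We say that $F$ has \emph{finite levels} if, for all $L$, every $a\in F(L)$ has level $\leq n$ for some $n$.
\end{defn}

The sections of level $\leq n$ form an increasing sequence of subgroups of $F(L)$, all containing $F(\cO_L)$. The aim of this section is the following criterion.

\begin{thm}\label{thm:generic}
Assume that $F$ has finite levels and that $F(K)\cong F(\P^1_K)$ for all function fields $K$. Then for all $X\in\Sm$ and $a\in F(X)$, there is a dense open $U\subseteq X$ such that $a_{|U}$ has a modulus.
\end{thm}

We first show that levels are controlled in codimension one. Let $P$, $D=\sum n_iD_i$ and $U$ be as in \ref{ssec:dilatation}. Let $\eta_i$ be the generic point of $D_i$, and let $R_i$ be the henselized local ring of $P^{(D)}$ at the generic point of $p_1^{-1}(D_i)$. By \ref{D1}, the two projections define a generic $n_i$-close pair $\cO^h_{P,\eta_i}\rightrightarrows R_i$. For $a\in F(U)$ we put
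\[
\delta a:=p_1^*a-p_2^*a\in F(U\times U).
\]

\begin{lemma}\label{lem:propagate}
Let $R$ be a geometric DVR, and let $\beta_1,\beta_2\colon\Spec R\to P$ send the generic point to $U$ and the closed point to $D$. Let $I\subseteq R$ be the ideal of $\beta_1^*D$. Then $\beta_1^*a-\beta_2^*a\in F^+(R)$ in each of the following cases:
\begin{enumerate}
\item $\delta a\in F(R_i)$ for all $i$, and $\beta_1\equiv\beta_2\bmod I\fm_R$.
\item $|D|$ is smooth, $\delta a\in F^+(R_i)$ for all $i$, and $\beta_1\equiv\beta_2\bmod I$.
\end{enumerate}
\begin{proof}
Since $F$ is unramified and $P^{(D)}$ is smooth, in both cases $\delta a$ extends to $P^{(D)}$. Let $\beta\colon\Spec R\to P^{(D)}$ be the lift given by \ref{D3}. Then $\beta_1^*a-\beta_2^*a=\beta^*\delta a$ lies in $F(R)$, and it remains to restrict it to the closed point.

In case (1) we have $\beta^*h_j\in\fm_R$, so the closed point factors through $\Delta$. The section $\Delta^*\delta a\in F(P)$ is zero, because it vanishes on $U$.

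In case (2) the closed point maps to the smooth scheme $p_1^{-1}(|D|)$. The restriction of $\delta a$ to this scheme is zero, because it vanishes at the generic points.
\end{proof}
\end{lemma}

\begin{cor}\label{cor:propagate}
The following statements hold.
\begin{enumerate}
\item In Definition \ref{def:level}, it is enough to check \eqref{eq:level} on generic pairs.
\item Let $a\in F(U)$ have level $\leq n_i$ at $\eta_i$ for all $i$. Let $\cO_L$ be a geometric DVR, and let $\rho\colon\Spec\cO_L\to P$ be such that $\rho^*D$ is a divisor of multiplicity $n>0$. Then $\rho^*a$ has level $\leq n+1$. If $|D|$ is smooth, it has level $\leq n$.
\end{enumerate}
\begin{proof}
For (1), spread the section out to $P-D_1$, where $D_1$ is a smooth irreducible divisor and $\cO_L=\cO^h_{P,\eta_1}$, and apply Lemma \ref{lem:propagate}(2) to $D=nD_1$. For (2), apply the lemma to the composites of $\rho$ with a close pair.
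\end{proof}
\end{cor}

The next estimate is the main step towards Theorem \ref{thm:generic}. The residue field extension in it is allowed to be inseparable.

\begin{prop}\label{prop:transfer}
Let $\cO_E\subseteq\cO_L$ be a finite extension of geometric DVRs whose ramification index $e$ is invertible in $k$. If $a\in F(L)$ has level $\leq e+1$, then $b:=\Tr_{L/E}(a)$ has level $\leq2$.
\begin{proof}
Let $z$ be a uniformizer of $\cO_E$.

\emph{Step 1: the residue field extension is separable.} The extension is tame, so $\cO_L=\cO_{E'}[s]/(s^e-cz)$, with $\cO_{E'}$ finite \'etale over $\cO_E$ and $c\in\cO_{E'}^\times$. By Corollary \ref{cor:propagate}(1), we only need to consider a generic $2$-close pair $\gamma_1,\gamma_2\colon\cO_E\to R$.

The two finite \'etale $R$-algebras $\cO_{E'}\otimes_{\gamma_i}R$ coincide modulo $\fm_R^2$. Since $R$ is henselian, they are identified with a single algebra $R'$, and the resulting maps $\gamma_1,\gamma_2\colon\cO_{E'}\to R'$ are congruent modulo $\gamma_1(z)^2$. As the pair is generic, $R'$ is a geometric DVR with uniformizer $\gamma_1(z)$. Since $e$ is invertible, we can write
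\[
\gamma_2(cz)=\varepsilon^e\gamma_1(cz)\quad\text{with }\varepsilon\in1+\gamma_1(z)R'.
\]
Put $R''=R'[\sigma]/(\sigma^e-\gamma_1(cz))$, which is a geometric DVR with uniformizer $\sigma$. Extend the two maps to $\cO_L\to R''$ by $\gamma_1(s)=\sigma$ and $\gamma_2(s)=\varepsilon\sigma$. They are congruent modulo $\sigma^{e+1}$, and each of them identifies $R''$ with $\cO_L\otimes_{\gamma_i}R$.

By hypothesis, $\alpha:=\gamma_1(a)-\gamma_2(a)$ lies in $F^+(R'')$. Transfers commute with base change, so
\[
\gamma_1(b)-\gamma_2(b)=\Tr_{R''/R}(\alpha)\in F(R).
\]
The restriction of this section to the closed point is $e$ times the transfer of the restriction of $\alpha$, hence zero.

\emph{Step 2: the general case.} We deform the extension to one as in Step 1. Spread it out to a finite flat map $\phi\colon W\to V$ of smooth affine schemes. Here $B=\{z=0\}\subseteq V$ is a smooth irreducible divisor with generic point $v$, we have $\cO_E=\cO^h_{V,v}$, and $\phi^*B=eT$ with $T$ smooth and irreducible. We may assume that $a\in F(W-T)$, that $V$ has \'etale coordinates $(z,y_1,\ldots,y_r)$, and that some functions $x_1,\ldots,x_r$ on $W$ restrict to \'etale coordinates on $T$.

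Let $\lambda$ be the coordinate of $\A^1$, put $V_1=V\times\A^1$, and consider the maps
\[
W\times\A^1\xrightarrow{(z,\ y_1+\lambda x_1,\ \ldots,\ y_r+\lambda x_r,\ \lambda)}\A^{r+2}\xleftarrow{(z,\,y_1,\,\ldots,\,y_r,\,\lambda)}V_1.
\]
Their fiber product is \'etale over $W\times\A^1$. Its fiber at $\lambda=0$ contains the graph of $\phi$ as an open and closed subscheme. Let $W_1$ be obtained by removing the rest of that fiber. Then the projection $\phi_1\colon W_1\to V_1$ restricts to $\phi$ at $\lambda=0$.

Replace $V_1$ by a Nisnevich neighborhood of $(v,0)$, and $W_1$ by a suitable open subscheme of its pullback that contains the point over $(v,0)$. By \cite[Tag 02LK]{Stacks}, we may then assume that $\phi_1$ is finite, hence flat. The map $\Spec\cO_E\to V\times0$ lifts to $\rho\colon\Spec\cO_E\to V_1$, and the base change of $\phi_1$ along $\rho$ is $\Spec\cO_L\to\Spec\cO_E$.

Let $B_1=\{z=0\}\subseteq V_1$. Then $\phi_1^*B_1=eT_1$, with $T_1$ \'etale over $T\times\A^1$. The map $T_1\to B_1$ is generically \'etale, because its Jacobian determinant
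\[
\det\bigl(\partial y_i/\partial x_j+\lambda\delta_{ij}\bigr)
\]
is a monic polynomial in $\lambda$. By Corollary \ref{cor:propagate}(2), the pullback $a_1\in F(W_1-T_1)$ of $a$ has level $\leq e+1$ at the generic points of $T_1$. By Step 1, its transfer $b_1\in F(V_1-B_1)$ has level $\leq2$ at the generic points of $B_1$. Since $B_1$ is smooth and $\rho^*B_1$ has multiplicity one, Corollary \ref{cor:propagate}(2) shows that $\rho^*b_1=b$ has level $\leq2$.
\end{proof}
\end{prop}

\begin{prop}\label{prop:curve}
Assume that $F(K)\cong F(\P^1_K)$ for all function fields $K$. Let $C$ be a curve over a function field $K$, let $\Sigma\subseteq C$ be a finite set of closed points, and let $a\in F(C-\Sigma)$ have level $\leq n_x$ at each $x\in\Sigma$. Then
\[
\langle a,f\rangle=0\quad\text{whenever }f\equiv1\bmod\sum_{x\in\Sigma}(n_x+1)x.
\]
\begin{proof}
For $x\in\Sigma$, choose $e_x\in\{n_x-1,n_x\}$ invertible in $k$. Choose $g\in K(C)^\times$ with $v_x(g-1)=e_x$ for all $x\in\Sigma$. Then $fg$ has the same property, and $\langle a,f\rangle=\langle a,fg\rangle-\langle a,g\rangle$. So it suffices to prove the vanishing for functions $f$ with $v_x(f-1)=e_x$ for all $x\in\Sigma$. We may also assume that $\div(f)\neq0$.

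Consider the finite flat map $t=1/(f-1)\colon C\to\P^1_K$. It sends each $x\in\Sigma$ to $\infty$, with ramification index $e_x$. Let $b\in F(\A^1_K)$ be the transfer of $a$. Since $\div(f)=t^*([-1]-[0])$, it is enough to show that $b$ is constant.

Over the henselization at $\infty$, the section $b$ is the sum of the local transfers of $a$ at the points of $t^{-1}(\infty)$. The points outside $\Sigma$ contribute regular sections. The points of $\Sigma$ contribute sections of level $\leq2$, by Proposition \ref{prop:transfer}. Hence $b$ has level $\leq2$ at $\infty$.

Let $\mu$ be a variable. In the coordinate $z=1/t$, the translation $t\mapsto t+\mu$ is $z\mapsto z/(1+\mu z)$, so it forms a $2$-close pair with the identity. Therefore $b(t+\mu)-b(t)$ extends to $\P^1_{K(\mu)}$ and vanishes at $\infty$. By hypothesis it is zero. As $F$ is unramified, $b(t+\mu)=b(t)$ holds in $F(\A^2_K)$, and setting $t=0$ shows that $b$ is constant.
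\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
We may assume that $X$ is connected. Since $k$ is perfect, \cite[Theorem 4.1]{dJ} gives a dense affine open $U\subseteq X$ and a finite \'etale surjection $U'\to U$, where $U'$ is a dense open subscheme of a smooth projective variety $P$. As $U'$ is affine, $P-U'$ is a union of prime divisors $D_i$. Let $a'\in F(U')$ be the pullback of $a$. Choose $n_i\geq2$ such that $a'$ has level $\leq n_i$ at the generic point of $D_i$, and put $D'=\sum n_iD_i$. By Corollary \ref{cor:propagate}(2), Proposition \ref{prop:curve} and Lemma \ref{lem:curve-test}, together with the inequality $n+2\leq2n$ for $n\geq2$, we obtain that
\begin{equation}\label{eq:upstairs}
a'\text{ has modulus }(P,2D').
\end{equation}

We descend this modulus by the classical approximation of units by norms. Choose $\theta\in\cO(U')$ whose trace to $\cO(U)$ is $1$. Let $(\ol U,D)$ be a proper modulus pair with interior $U$, and let $Q$ be the closure of the graph of $U'\to U$ in $P\times\ol U$. Since $U'\to U$ is proper, the pullbacks of $D$ and $D'$ to $Q$ both have support $Q-U'$. After replacing $D$ by a multiple, we may assume that $D'\leq D$ on $Q$ and that $\theta\in\Gamma(Q,\cO(D))$. We claim that $a_{|U}$ has modulus $(\ol U,3D)$.

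Let $\gamma\colon C\to\ol U$ be as in Lemma \ref{lem:curve-test}, put $\fd=\gamma^*D$, and let $f\equiv1\bmod3\fd$. Since $F$ has finite levels, Proposition \ref{prop:curve} gives an integer $m\geq3$, depending on $\gamma$, such that
\begin{equation}\label{eq:nonuniform}
\langle\gamma^*a,g\rangle=0\quad\text{for all }g\equiv1\bmod m\fd.
\end{equation}
In particular, we may assume that $\fd\neq0$. Let $C'\to C$ be the finite map of regular curves, with $C'$ possibly disconnected, that extends the pullback of $U'\to U$. It comes with a map to $Q$, hence with a map $\gamma'\colon C'\to P$.

Let $A$ be the semilocal ring of $C$ at $|\fd|$, and let $\tau\in A$ be an equation of $\fd$. The function $\tau\theta$ is regular at the points of $C'$ over $\fd$. So the norm $N$ of $C'/C$ satisfies $N(1+\theta y)=1+y+\sum_{j\geq2}c_jy^j$ with $c_j\in\tau^{-j}A$. As $2j-3\geq1$ for $j\geq2$, we get
\[
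N(1+\theta\tau^3w)=1+\tau^3\bigl(w+\tau q(w)\bigr)\quad\text{for some }q\in A[w].
\]
By successive approximation, the map $w\mapsto w+\tau q(w)$ is surjective on $A/\tau^m$. Hence there is $w\in A$ such that $f':=1+\theta\tau^3w$ satisfies $N(f')\equiv f\bmod\tau^m$. Moreover $f'\equiv1\bmod\tau^2$, so $f'\equiv1\bmod\gamma'^*(2D')$. Since $\div(Nf')$ is the pushforward of $\div(f')$, we have
\[
\langle\gamma^*a,f\rangle=\langle\gamma'^*a',f'\rangle+\langle\gamma^*a,f/N(f')\rangle.
\]
The first term vanishes by \eqref{eq:upstairs}, and the second by \eqref{eq:nonuniform}.
\end{proof}

\section{Application to extensions}

We now check that an extension of reciprocity sheaves satisfies the hypotheses of Theorem \ref{thm:generic}. Reciprocity sheaves are unramified by Theorem \ref{thm:saito}(2). Sharper forms of the two assertions of the next lemma can be found in \cite{KSY1} and \cite{RS}, and we include a direct proof of what we need.

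\begin{lemma}\label{lem:rsc-level}
Let $F\in\RSC_{\Nis}$. Then $F(K)\cong F(\P^1_K)$ for all function fields $K$, and $F$ has finite levels.
\begin{proof}
Let $b\in F(\P^1_K)$. Lemma \ref{lem:curve-test}, applied to the curve $\P^1_{K(t)}$ and to a function with divisor $[t]-[\infty]$, gives $b(t)=b(\infty)$ in $F(K(t))$. So $b$ is constant.

Now let $P\in\Sm$ be connected, let $D\subseteq P$ be a smooth irreducible divisor with generic point $\eta$, and let $a\in F(P-D)$. After shrinking $P$, choose \'etale coordinates $x_1,\ldots,x_d$ such that $s=x_1+\dots+x_d$ is an equation of $D$. The projection $P\to\A^{d-1}$ that forgets $x_j$ is smooth, and it is \'etale on $D$. Its generic fiber is an open subscheme of a curve $C_j$ over $K_j:=k(\A^{d-1})$, and $\eta$ is a closed point of $C_j$.

Fix a modulus of $a$. Choose an effective divisor $\fd_j$ on $C_j$ that dominates the pullback of this modulus and satisfies $C_j-|\fd_j|\subseteq P-D$. We may assume that $\eta$ has the same multiplicity $n\geq1$ in all the $\fd_j$. We claim that
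\begin{equation}\label{eq:regular}
\gamma(a)-\gamma'(a)\in F(R)\quad\text{for every $(n+1)$-close pair }\gamma,\gamma'\colon\cO^h_{P,\eta}\to R.
\end{equation}
By Lemma \ref{lem:propagate}(1) applied to $(n+1)D$, this implies that $a$ has level $\leq n+2$.

Since $R$ is henselian, we can pass from $\gamma$ to $\gamma'$ by changing one coordinate at a time, through maps congruent to $\gamma$ modulo $\gamma(s)^{n+1}$. So we may assume that $\gamma$ and $\gamma'$ agree on $K=K_j$ for some $j$. Write $C=C_j$, $\fd=\fd_j$ and $E=\Frac(R)$. The two maps give sections $\Gamma$ and $\Gamma'$ of $C_R=C\times_K\Spec R$. They lie in the smooth locus, and they meet $\fd_R$ only at their common closed point $\xi$.

Put $\sigma=\gamma(s)$ and $\sigma'=\gamma'(s)$. The divisor $\Gamma-\Gamma'$ has the local equation $(s-\sigma)/(s-\sigma')$ at $\xi$. On the component of $\fd_R$ through $\xi$ we have $s^n=0$, so on its generic fiber
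\[
\frac{s-\sigma}{s-\sigma'}=1+(\sigma-\sigma')\sum_{i=0}^{n-1}\frac{s^i}{\sigma'^{\,i+1}}.
\]
Since $\sigma-\sigma'\in\sigma'^{\,n+1}R$, this function extends to a unit on the whole component.

Let $A$ be the semilocal ring of $C_R$ at the closed points of $\fd_R$, and let $u$ be an equation of $\Gamma-\Gamma'$ on $\Spec A$. We have just shown that $u_{|\fd_E}$ extends to a unit on $\fd_R$. This unit lifts to $A^\times$, so we may assume that $u\equiv1$ on $\fd_E$. The divisor $Z=\Gamma-\Gamma'-\div(u)$ does not meet $\fd_R$. Its support is proper over $R$ and contained in the affine scheme $(C-|\fd|)_R$, hence finite over $R$. Thus $Z$ defines a finite correspondence from $\Spec R$ to $P-D$. Apply Lemma \ref{lem:curve-test} to $u$ on the normalization of $C_E$, after descending the data to a function field contained in $E$. It gives $\gamma(a)-\gamma'(a)=Z^*a$ in $F(E)$, which proves \eqref{eq:regular}.
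\end{proof}
\end{lemma}

\begin{lemma}\label{lem:ext-level}
Let $0\to F'\to F\to F''\to0$ be an exact sequence of unramified sheaves with transfers. If $F'$ and $F''$ have finite levels, then so does $F$.
\begin{proof}
Let $P\in\Sm$, let $D=\{s=0\}$ be a smooth irreducible divisor with generic point $\eta$, and let $a\in F(P-D)$. Choose $n$ such that the image $a''$ of $a$ in $F''$ has level $\leq n$ at $\eta$. Then $\delta a''$ extends to $P^{(nD)}$. This extension lifts to a section $b\in F(Q)$ on a Nisnevich neighborhood $Q$ of the point $\Delta(\eta)\in P^{(nD)}$. Let $T\subseteq Q$ be the smooth divisor $p_1^{-1}(D)$. Then
\[
c:=\delta a-b\in F'(Q-T).
\]
Choose $m$ such that $c$ has level $\leq m$ at the generic points of $T$.

Let $\gamma_1,\gamma_2\colon\Spec R\to P$ come from an $(n+m)$-close pair at $\eta$, and put $\sigma=\gamma_1^*s$. Let $\beta_1$ and $\beta_2$ be the lifts of $(\gamma_1,\gamma_2)$ and $(\gamma_1,\gamma_1)$ to $P^{(nD)}$. We have $\beta_1^*h_j\in\sigma^mR$ and $\beta_2^*h_j=0$. So the two maps are congruent modulo $\sigma^m$, and they send the closed point to $\Delta(\eta)$. Since $R$ is henselian, they lift to $Q$ through the chosen point, and the lifts are still congruent modulo $\sigma^m$. As $\beta_2^*\delta a=0$, we get
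\[
\gamma_1^*a-\gamma_2^*a=\beta_1^*\delta a-\beta_2^*\delta a=(\beta_1^*b-\beta_2^*b)+(\beta_1^*c-\beta_2^*c).
\]
The first term lies in $F^+(R)$ because $b$ is defined on all of $Q$. The second lies in $(F')^+(R)$ by Lemma \ref{lem:propagate}(2) applied to $(Q,mT)$. Hence $a$ has level $\leq n+m$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
Let $X\in\Sm$, and let $Z\subseteq X$ be closed of codimension $\geq c$. By Theorem \ref{thm:saito}(2), the groups $H^i_Z(X,F')$ and $H^i_Z(X,F'')$ vanish for $i<c$. The same then holds for $F$, so $F$ is unramified. The kernel of the restriction $F(\P^1_K)\to F(K)$ to $\infty$ is a left exact functor of $F$, so it vanishes by Lemma \ref{lem:rsc-level}. Finally, $F$ has finite levels by Lemmas \ref{lem:rsc-level} and \ref{lem:ext-level}. Thus Theorem \ref{thm:generic} applies to $F$.

Let $F_0\subseteq F$ be the subsheaf with transfers generated by the sections that have a modulus. It contains $F'$, and it is a reciprocity sheaf by Theorem \ref{thm:saito}(1). The sheaf $F/F_0$ is a quotient of $F''$, so it is a reciprocity sheaf too, and in particular it is unramified. Every section of $F/F_0$ lifts to $F$ on a dense open subset, so by Theorem \ref{thm:generic} it vanishes on a smaller dense open subset. Therefore $F/F_0=0$.
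\end{proof}

\section{The cohomology of a reciprocity sheaf}

We start by extending cohomology classes to a compactification. The lemma below is close to results of \cite{KMSY2}, and its proof uses the local structure of relative Riemann--Zariski spaces (compare \cite{Tem}).

Let $(\ol X,D)$ be a proper modulus pair with interior $X$. The blow-ups $\ol X_\alpha\to\ol X$ along closed subschemes supported on $D$ form a cofiltered system, which is stable under further blow-ups of the same kind. Let $j_\alpha\colon X\to\ol X_\alpha$ be the inclusions.

\begin{lemma}\label{lem:extend}
For every abelian sheaf $\cF$ on $X_{\Nis}$, we have
\[
\varinjlim_\alpha H^i(\ol X_\alpha,j_{\alpha*}\cF)\cong H^i(X,\cF).
\]
\begin{proof}
We use the Leray spectral sequence and the continuity of cohomology for cofiltered limits of coherent topoi \cite[VI, \S8.7]{SGA4}. They reduce us to showing that, for $q>0$, every local section of $R^qj_{\alpha*}\cF$ vanishes at a later stage. We may assume that $\ol X_\alpha=\ol X$ and that the section comes from $c\in H^q(U\times_{\ol X}X,\cF)$, with $U\to\ol X$ \'etale of finite type.

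Put $U_\alpha=U\times_{\ol X}\ol X_\alpha$, and let $S_\alpha\subseteq U_\alpha$ be the set of points where the germ of $c$ in $R^qj_{\alpha*}\cF$ is nonzero. A Nisnevich neighborhood of a point $u$ splits over a dense open subset of $\ol{\{u\}}$. Hence $S_\alpha$ is closed, and so compact, in the constructible topology. Suppose that all the $S_\alpha$ are nonempty. Then there is a compatible family of points $u_\alpha\in S_\alpha$, with images $x_\alpha\in\ol X_\alpha$ lying over $D$. Put
\[
A_0=\varinjlim\cO_{\ol X_\alpha,x_\alpha},\qquad A=\varinjlim\cO^h_{U_\alpha,u_\alpha},
\]
and let $f\in A_0$ be an equation of $D$. The class $c$ is nonzero on $\Spec A[1/f]$. We obtain a contradiction by showing that $A[1/f]$ is a henselian local ring.

By construction, $f$ is not a zero divisor, and every finitely generated ideal of the local ring $A_0$ that contains a power of $f$ is principal. Put $J=\bigcap_nf^nA_0$, so that $fJ=J$. By considering the ideals $(g,f^n)$, we see that every $g\notin J$ divides a power of $f$. It follows that $(A_0/J)[1/f]$ is a field. It also follows that, of any two elements outside $J$, one divides the other. So $A_0/J$ is a valuation ring.

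The ring $A/JA$ is local and ind-\'etale over $A_0/J$, so it is a normal domain. Hence $(A/JA)[1/f]$ is a domain that is ind-\'etale over a field, and so it is a field. By flatness $f$ acts invertibly on $JA$, so $JA$ is also an ideal of $A[1/f]$. The pair $(A,JA)$ is henselian, and this property depends only on the nonunital ring $JA$. Therefore $(A[1/f],JA)$ is a henselian pair whose quotient is a field, as required.
\end{proof}
\end{lemma}

From now on $F$ is a reciprocity sheaf. The next lemma constructs a local Gysin map with modulus without transversality. The fiber product used in it is modelled on Quillen's proof of the Gersten conjecture \cite[\S7]{Qui}.

\begin{lemma}\label{lem:gysin}
Let $P\in\Sm$, and let $B=\{z=0\}$ be a smooth divisor. Let $\iota\colon W\to P$ be a smooth connected closed subscheme of codimension $m$ such that $dz\neq0$ in $\Omega^1_{k(W)/k}$. Let $w$ be a generic point of $W\cap B$, and put $G=F\langle m\rangle$. After replacing $P$ by a Nisnevich neighborhood of $w$, there is a map
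\[
\iota_*\tF_{(W,\iota^*B)}[-m]\to\tG_{(P,B)}\quad\text{in }D(P_{\Nis})
\]
which agrees with the Gysin map of $W-B\subseteq P-B$ on the henselization of $P$ at each generic point of $W$.
\begin{proof}
We shrink $P$ around $w$ freely. So we may assume that $\iota^*B=eT$ with $T$ smooth. Let $d=\dim W$, and choose $x_2,\ldots,x_d\in\cO_{W,w}$ restricting to \'etale coordinates on $T$.

The differentials of the elements of $\fm_w$ span $\Omega^1_{k(W)/k}$, since $d(sx)=s\,dx+x\,ds$ for a uniformizer $s$. So we can modify the $x_j$ one at a time by elements of $\fm_w$, until $dz,dx_2,\ldots,dx_d$ is a basis of $\Omega^1_{k(W)/k}$. Lift the $x_j$ to $P$, and consider
\[
q=(z,x_2,\ldots,x_d)\colon P\to\A^d.
\]
The form $dz$ is nonzero in $\Omega^1_P\otimes k(w)$ and restricts to zero on $T$, while the $dx_j$ restrict to a basis of $\Omega^1_T$. Hence we may assume that $q$ is smooth. By construction, $q_{|W}$ is quasi-finite at $w$ and generically \'etale.

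Put $P_1=W\times_{\A^d}P$. The first projection $P_1\to W$ is smooth, with the section $\iota_1=(\mathrm{id},\iota)$. Let $\phi\colon P_1\to P$ be the second projection, so that $\phi\iota_1=\iota$. The divisor $\phi^*B$ is the pullback of $eT$ along the first projection. Thus its support is smooth and transversal to $\iota_1(W)$. Being a base change of $q_{|W}$, the map $\phi$ is quasi-finite at $\iota_1(w)$ and \'etale at the generic point of $\iota_1(W)$.

Replace $P$ by a Nisnevich neighborhood of $w$, and $P_1$ by a suitable open subscheme of its pullback containing $\iota_1(W)$. By \cite[Tag 02LK]{Stacks}, we may then assume that $\phi$ is finite, hence flat. The transpose of its graph is a morphism $(P,B)\to(P_1,\phi^*B)$ in $\MCor$, and $\phi_*$ is exact. We define the required map as the composite
\[
\iota_*\tF_{(W,eT)}[-m]=\phi_*\iota_{1*}\tF_{(W,eT)}[-m]\xrightarrow{\phi_*g_{\iota_1}}\phi_*\tG_{(P_1,\phi^*B)}\xrightarrow{\Tr_\phi}\tG_{(P,B)}.
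\]

Let $\xi$ be a generic point of $W$. At $\iota_1(\xi)$, the map $\phi$ is \'etale with trivial residue field extension. So the base change of $P_1$ to the henselization $P^h_\xi$ has a component that maps isomorphically to $P^h_\xi$, and $\iota_1$ factors through this component. On the corresponding summand $\Tr_\phi$ is the identity. The last assertion now follows from the compatibility of Gysin maps with \'etale base change.
\end{proof}
\end{lemma}

\begin{prop}\label{prop:constant}
Let $Y\in\Sm$, and let $\pi\colon V\to Y\times\P^1$ be a proper morphism which is an isomorphism over $Y\times\A^1$ and for which $V_\infty:=\pi^*(Y\times\infty)$ is a Cartier divisor. Then the image of
\[
H^i(V,\tF_{(V,V_\infty)})\to H^i(Y\times\A^1,F)
\]
consists of classes pulled back from $Y$.
\begin{proof}
We may assume that $Y$ is connected. We may also replace $V$ by a normalized blow-up of $Y\times\P^1$, with center over $\infty$, that dominates it \cite[Tag 081T]{Stacks}. Then $V$ is normal, integral and projective over $Y$. Every coherent sheaf on $Y$ is a quotient of a vector bundle, so $V$ embeds in a projective bundle $\Pi\to Y$, say of relative dimension $m$. Put
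\[
P=\Pi\times\P^1,\qquad B=\Pi\times\infty,\qquad G=F\langle m\rangle.
\]
We obtain a closed immersion $\iota\colon V\to P$ of codimension $m$ with $\iota^*B=V_\infty$. Over $Y\times\A^1$ it is a section $\iota^\circ$ of the projective bundle $\Pi\times\A^1\to Y\times\A^1$.

By Theorem \ref{thm:saito}(2) and the coniveau spectral sequence, the complex $R\underline{\Gamma}_V\tG_{(P,B)}$ lies in degrees $\geq m$. Let $\cH$ be its cohomology sheaf in degree $m$. For $U\to P$ \'etale and $W=V\times_PU$, the same spectral sequence gives
\begin{equation}\label{eq:cousin}
\cH(U)=\ker\Bigl(\bigoplus_{\xi\in W^{(0)}}H^m_\xi(U,G)\xrightarrow{(\partial_w)}\bigoplus_{w\in W^{(1)}}H^{m+1}_w(U,\tG_{(P,B)})\Bigr).
\end{equation}

Let $b$ be a section of $\iota_*\tF_{(V,V_\infty)}$ on $U$. The Gysin map of $\iota^\circ$ sends it to an element $g(b)\in\bigoplus_\xi H^m_\xi(U,G)$, and $\partial_wg(b)=0$ for $w$ outside $B$. Now let $w\in W^{(1)}$ lie over $B$. The scheme $W$ is smooth at $w$, because it is normal and $k$ is perfect. If $z$ is a coordinate of $\P^1$ at $\infty$, then $dz\neq0$ at the generic points of $W$, because $W$ is generically \'etale over $Y\times\P^1$. So Lemma \ref{lem:gysin} applies, and shows that $g(b)$ comes from a section of $\cH$ on a Nisnevich neighborhood of $w$. By excision, $\partial_wg(b)=0$.

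By \eqref{eq:cousin}, we have defined a map of sheaves $\iota_*\tF_{(V,V_\infty)}\to\cH$. It induces
\begin{equation}\label{eq:global-gysin}
\iota_*\tF_{(V,V_\infty)}[-m]\to\cH[-m]\to R\underline{\Gamma}_V\tG_{(P,B)}\to\tG_{(P,B)}.
\end{equation}
The restriction of \eqref{eq:global-gysin} to $P-B$ is $g_{\iota^\circ}$. Indeed, $g_{\iota^\circ}$ factors uniquely through the complex with supports in $V$. This complex lies in degrees $\geq m$, so the factorization is determined by the induced map to $\cH$.

Finally, let $\beta\in H^i(V,\tF_{(V,V_\infty)})$, with restriction $\beta^\circ\in H^i(Y\times\A^1,F)$. By \eqref{eq:global-gysin}, the class $g_{\iota^\circ}(\beta^\circ)\in H^{i+m}(\Pi\times\A^1,G)$ extends to $H^{i+m}(P,\tG_{(P,B)})$. Since $(P,B)=\bcube_\Pi$, Theorem \ref{thm:saito}(3) shows that it is the pullback of a class $\alpha\in H^{i+m}(\Pi,G)$. By Theorem \ref{thm:BRS}(2), the class $\beta^\circ=\tr(g_{\iota^\circ}(\beta^\circ))$ is the pullback of $\tr(\alpha)\in H^i(Y,F)$.
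\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:cohomology}]
Let $X\in\Sm$ and $a\in H^i(X,F)$. By Lemma \ref{lem:extend} and \eqref{eq:union}, there is a proper modulus pair $\cX=(\ol X,D)$ with interior $X$ such that $a$ extends to $H^i(\ol X,\tF_{\cX})$. By \eqref{eq:ext}, this extension defines a class $\tilde a\in\Ext^i_{\MNST}(\Ztr(\cX),\tF)$, which maps to $a$ under \eqref{eq:restriction}.

Let $Y\in\Sm$ and $H\in\MCor(\bcube_Y,\cX)$. Again by \eqref{eq:ext}, the class $H^*\tilde a$ is represented in $H^i(V,\tF_{(V,V_\infty)})$ for some $V$ as in Proposition \ref{prop:constant}. By the naturality of \eqref{eq:restriction}, its restriction to $Y\times\A^1$ is $H^*a$. Hence $H^*a$ is pulled back from $Y$, and its restrictions to $Y\times0$ and $Y\times1$ agree. This shows that $a$ has modulus $\cX$.
\end{proof}

\subsection{Consequences}
The remaining statements of the introduction now follow by the arguments of the homotopy invariant case \cite{Voe}.

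\begin{cor}\label{cor:zariski}
Let $F\in\RSC$. Then $H^i_{\Zar}(-,F_{\Zar})\cong H^i_{\Nis}(-,F_{\Nis})$ for all $i\geq0$, and these presheaves have reciprocity.
\begin{proof}
By the injectivity theorem \cite[Theorem 6]{KSY1}, a presheaf with reciprocity that vanishes on function fields has zero Zariski sheafification. By Theorem \ref{thm:saito}(1), this applies to the kernel and the cokernel of $F\to F_{\Nis}$, so $F_{\Zar}=F_{\Nis}$. By Theorem \ref{thm:cohomology}, it also applies to $H^q_{\Nis}(-,F_{\Nis})$ for $q>0$. Hence the Leray spectral sequence for the change of topology degenerates.
\end{proof}
\end{cor}

\begin{cor}\label{cor:DR}
Let $\DR(k)\subseteq D(\NST)$ be the full subcategory of complexes whose cohomology sheaves lie in $\RSC_{\Nis}$.
\begin{enumerate}
\item It is a triangulated subcategory, closed under direct sums, and it contains $\DM(k)$. The standard $t$-structure restricts to it, with heart $\RSC_{\Nis}$.
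\item It is stable under $R\uHom(\Ztr(X),-)$ for all $X\in\Sm$.
\end{enumerate}
\begin{proof}
By Theorems \ref{thm:saito}(1) and \ref{thm:extension}, $\RSC_{\Nis}$ is a Serre subcategory of $\NST$ closed under direct sums. It contains the homotopy invariant sheaves. This proves (1).

For (2), we first note that if $F\in\RSC$, then $F(X\times-)\in\RSC$. Indeed, by Remark \ref{rmk:compare}, a section of $F(X\times Y)$ has a modulus of the form $(\ol X\times\ol Y,\ D\times\ol Y+\ol X\times E)$. If $H\in\MCor(\bcube_T,(\ol Y,E))$, then $\mathrm{id}_X\times H$ is a morphism from $\bcube_{X\times T}$ to this pair. So the same section, viewed as a section of $F(X\times-)$ on $Y$, has modulus $(\ol Y,E)$.

Now let $M\in\DR(k)$. The cohomology sheaves of $R\uHom(\Ztr(X),M)$ are the abutment of a spectral sequence whose term $E_2^{i,j}$ is the sheafification of $H^i(X\times-,\cH^jM)$. By Theorem \ref{thm:cohomology} and the previous paragraph, these terms are reciprocity sheaves. For $i>\dim X$ they vanish on function fields, so they are zero. The abutment therefore has a finite filtration whose graded pieces are reciprocity sheaves, and Theorem \ref{thm:extension} completes the proof.
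\end{proof}
\end{cor}

\end{document}
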